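\documentclass{amsart}
\usepackage{amssymb,tikz-cd}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\UU}{\mathbb U}\newcommand{\FM}{\mathbb{FM}}
\newcommand{\Wb}{\overline W}\newcommand{\ii}{{\rm i}}
\newcommand{\bQ}{\mathbf Q}\newcommand{\kk}{\mathsf k}
\newcommand{\cc}[1]{\mathcal{#1}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\im}{im}\DeclareMathOperator{\Imm}{Im}
\DeclareMathOperator{\Ree}{Re}\DeclareMathOperator*{\Res}{Res}

\begin{document}
\title[Wall crossing for Grassmann flips]{Wall Crossing in All Genera and Fourier--Mukai Transforms for Grassmann Flips}
\author{Claude}
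\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare, in all genera, the Gromov--Witten theories of smooth projective varieties related by a Grassmann flip or flop. For a flop, the two theories are related by analytic continuation and by the symplectic transformation that the Fourier--Mukai equivalence induces. For a flip, a quantized symplectic transformation takes the theory of one side to the product of the theories of the other side and of resolutions of the deeper degeneracy loci. This transformation is obtained by applying explicit Fourier--Mukai transforms to the fundamental solution and expanding at infinity.
\end{abstract}
\maketitle

\section{Introduction}

Ruan's crepant transformation conjecture (see \cite{CR}) predicts that a flop changes Gromov--Witten theory only by an analytic continuation and a symplectic transformation. According to Iritani \cite{IriInt}, this transformation should come from a derived equivalence. For a flip, one expects the theory of one side to break into pieces, one of which is the theory of the other side. The pieces should again be singled out by Fourier--Mukai functors \cite{IriDisc}.

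Priddis, Shoemaker and Wen \cite{PSW} confirmed Iritani's prediction for the local model of a Grassmann flop over a smooth base. Their theorem concerns genus zero $I$-functions, and the two vector bundles that define the model are split and of equal rank. We treat projective varieties that are only locally of this form, with arbitrary ranks, and we compare the full theories in all genera.

\subsection{Grassmann flips}
Fix $0\le m\le n$ and put $\delta=n-m$. Let $R=\CC^r$ and $G={\rm GL}(R)$, and let
\[
V=\Hom(\CC^m,R)\times\Hom(R,\CC^n),
\]
with points $(a,b)$. The product $ba$ identifies $V/\!/G$ with the variety of matrices of rank at most $r$.

\begin{Definition}
A \emph{Grassmann wall} of type $(r,m,n)$ is a $G$-variety $W$ with an invariant morphism to a projective variety $Y$, subject to the following condition. There are a smooth surjection $Y'\to Y$ and a smooth morphism $Y'\to V/\!/G$ such that $W$ and $V$ pull back to isomorphic $G$-schemes over $Y'$.
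\end{Definition}

Let $W^+$ be the locus where $b$ is injective, and $W^-$ the locus where $a$ is surjective. The GIT quotients $X_\pm=W^\pm/G$ are smooth and projective. We call $X_+\dashrightarrow X_-$ a \emph{Grassmann flop} if $\delta=0$ and a \emph{Grassmann flip} if $\delta>0$, allowing $X_-$ to be empty.

For $s\le r$, let $W_s$ be the fixed locus of the last $r-s$ factors of the diagonal torus. It is a wall of type $(s,m,n)$ over the locus $Y_s\subset Y$ of rank at most $s$. We denote its quotients by $X^s_\pm$. Over $Y_{r-1}$ the spaces $\CC^m$ and $\CC^n$ glue to vector bundles $F$ and $E$.

\begin{Example}
Let $\phi\colon F\to E$ be a map of vector bundles on a smooth projective variety, transverse to the rank stratification. The factorizations $F\to R\to E$ of $\phi$ form a wall over the locus where $\operatorname{rk}\phi\le r$. This gives all Grassmann bundles and the two resolutions of a determinantal variety. The tautological map on $\mathbb P(\Hom(F,E)\oplus\cc O)$ gives projective completions of the spaces of \cite{PSW}, for arbitrary $E$ and $F$. Finally, the deformation to the normal cone of a smooth subvariety is a wall of type $(1,1,n)$, with $X_+$ the blowup of $X_-$.
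\end{Example}

\subsection{Statement of theorem}
On each quotient put $h=c_1(R^\vee)$. We weight a curve class $\gamma$ by $Q^\beta q^{h\cdot\gamma}$, where $\beta$ is the numerical class of its image in $Y$. Let $M_X(\tau)$ be the fundamental solution of the big quantum connection of $X$, and $\cc A_{X,\tau}$ the total ancestor potential. All our series are homogeneous, so we may set $z=1$ when convenient. Iritani's integral structure is then $\Psi=\hat\Gamma_X(2\pi\ii)^{\deg}\operatorname{ch}$, where $\deg$ is the complex degree.

Let $\cc J$ be the set of the $\delta$ numbers $j\in\frac12+\ZZ$ with $-\delta/2\le j<\delta/2$. For $J\subset\cc J$ with $|J|\le r$, put $X_J=X_-^{r-|J|}$. In Section~\ref{s:FM} we define a Fourier--Mukai transform $\FM_J$ and a linear map $\UU_J$ that make the diagram
\[
\begin{tikzcd}
K^0(X_+)\ar[r,"\FM_J"]\ar[d,"\Psi"]&K^0(X_J)\ar[d,"\Psi"]\\
H^*(X_+)\ar[r,"\UU_J"]&H^*(X_J)
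\end{tikzcd}
\]
commute. The kernel of $\FM_\varnothing$ is the structure sheaf of $X_+\times_YX_-$. Set $\zeta=\log q+\pi\ii(n-r)$. If $\delta>0$, also set $y=q^{1/\delta}$, $\log y_j=(\zeta+2\pi\ii j)/\delta$, and
\[
\tau_J^\circ=-\sum_{j\in J}\bigl(\delta y_j+(c_1(E)-c_1(F))\log y_j-\pi\ii(c_1(E)-h)\bigr).
\]

\begin{Theorem}\label{main}
Let $W$ be a Grassmann wall with $0<r<n$.
\begin{enumerate}
\item Suppose $\delta=0$, and let $\cc G\colon H^*(X_+)\to H^*(X_-)$ be the graph correspondence. Expand $M_{X_+}(\tau)$ and the ancestor invariants of $X_+$ in $Q$ and $\tau$. The coefficients converge for small $q\ne0$ and continue meromorphically along the strip $|\Imm\zeta|<\pi$. The map $\UU=\UU_\varnothing$ is symplectic, and after continuation
\begin{equation}\label{e:flop}
\UU\,q^{h/z}M_{X_+}(\tau)=q^{h/z}M_{X_-}(\cc G\tau)\,\cc G .
\end{equation}
In every genus, $\cc G$ identifies the continued ancestor invariants of $X_+$ with those of $X_-$.
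\item Suppose $\delta>0$. There are classes $\tau_J\in H^*(X_J)$ and maps $\Theta_J\colon H^*(X_+)\to H^*(X_J)[\![z]\!]$, with $\tau_J-\tau_J^\circ$ and $\Theta_J$ defined over $\CC[y^{\pm1/2}][\![Q,\tau]\!]$, that have the following properties.
\begin{enumerate}
\item At $z=1$, coefficientwise in $Q$ and $\tau$, there is an asymptotic expansion
\begin{equation}\label{e:flip}
\UU_J\,q^hM_{X_+}(\tau)\sim q^hM_{X_J}(\tau_J)\,\Theta_J
\end{equation}
as $q\to\infty$ with $0<\Imm\zeta<\pi$.
\item The map $\tau\mapsto(\tau_J)_J$ has invertible differential. For suitable non-zero constants $c_J$, the map $\Theta=(c_J\Theta_J)_J$ is an isomorphism of big quantum $D$-modules that preserves the pairings.
\item In the sense of \eqref{e:quant}, $\hat\Theta\,\cc A_{X_+,\tau}=\prod_J\cc A_{X_J,\tau_J}$.
\end{enumerate}
\end{enumerate}
\end{Theorem}

Disconnected varieties are treated one component at a time. The statements are formal in $Q$ and $\tau$, and we make no claim of convergence in these variables.

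\subsection{Strategy of proof}
For a general wall there is no explicit $I$-function. We construct a smooth compactification $\Wb$ of $W$ and obtain $I$-functions of $X_\pm$ by applying shift operators to its equivariant fundamental solution. Each Novikov coefficient has bounded support and is hypergeometric along the fixed loci. This is enough to write it as a finite sum of products of Mellin--Barnes integrals in one variable, which gives \eqref{e:flop} and \eqref{e:flip}.

For higher genus, we use that $X_+$ and all the $X_J$ are torus-fixed components of $\Wb$. By localization, each of their theories is a summand of the theory of $\Wb$. An inverse Fourier transform of the $I$-function produces an object over a field $\kk$ that has two completions. In one completion this object is the summand attached to $X_J$. In the other it is a piece of the summand attached to $X_+$. Comparing the two descriptions proves the theorem.

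\subsection{Relation to other work}
Local Grassmann flops were studied in \cite{PSW,LSW}, and their projective completions over a point in \cite{CT1}. Those local models carry a torus action, which we do not assume. Our path of continuation is that of \cite{PSW}, with $X_+$ and $X_-$ exchanged. For $r=1$, invariance under ordinary flops is known in genus zero \cite{LLQW}. For simple flops it is known in all genera \cite{ILLW}, and Chen--Tseng \cite{CT2} identified the symplectic transformation with the Fourier--Mukai transform.

For $\delta>0$ and $r=1$, formal genus zero decompositions are due to Iritani--Koto \cite{IK}, Iritani \cite{IriBl} and Gu--Yu--Yu \cite{GYY}. Shen--Shoemaker \cite{SS} compared asymptotics with Fourier--Mukai functors for standard flips at $Q=\tau=0$. Ciocan-Fontanine--Koto \cite{CK} proved a mirror theorem for flag bundles and announced a genus zero decomposition for them. Higher genus decompositions for split toric bundles were proved by Coates--Givental--Tseng \cite{CGT}. The varieties $X_J$ are those that occur in the semiorthogonal decompositions of Toda \cite{Toda} and Jiang \cite{Jiang}.

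We borrow from \cite{IK,IriBl} the use of shift operators and of discrete and continuous Fourier transforms. Proposition~\ref{p:mirror} is a non-abelian case of the Iritani--Sanda reduction conjecture \cite[Conjecture 1.8]{IriBl}. The combination of higher genus localization with saddle-point expansions follows \cite{Gi,Brown,CGT}. The space $\Wb$ is a two-sided version of Weitsman's cut \cite{We}.

\section{Geometric setup}

A one-parameter subgroup of $G$ has a limit at $(a,b)$ exactly when its weight spaces satisfy $\im a\subset R_{\ge0}$ and $R_{>0}\subset\ker b$. Hence $\im a$ and $\ker b$ are defined at each point of $W$, independently of the local model. The spaces below are built from these subspaces, and their local properties can be checked on $V$. The bundles $E$ and $F^\vee$ are the weight spaces of the normal bundle of $W_{r-1}$. They descend to $Y_{r-1}$ because they do so in the local model.

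Let $T\subset G$ be the diagonal torus. Write $R=\bigoplus R_l$ and $\lambda_l=-c_1(R_l)$, so that $h=\sum\lambda_l$. Let $a_l$ and $b_l$ be the components of $a$ and $b$. For $A\subset[r]=\{1,\dots,r\}$ with complement $C$, let $W_A$ be the fixed locus of the subtorus $T_C$. Its normal bundle is $\bigoplus_{l\in C}\Hom(R_l,E)\oplus\Hom(F,R_l)$. Put $\sn x=\sin(\pi x)/\pi$ and
\[
\Delta_A=\prod_{l'<l\text{ in }A}(\lambda_l-\lambda_{l'}),\qquad
\Delta^{\sn}_A=\prod_{l'<l\text{ in }A}\sn(\lambda_l-\lambda_{l'}).
\]
We omit the subscript when $A=[r]$. An expression such as $\Gamma(x+E)$ denotes the product over the Chern roots of $E$, and $e(x+E)$ is the product of the linear factors.

\subsection{Cohomology}
Every anti-invariant class in $H_T^*$ of a $G$-space is uniquely $\Delta$ times a class in $H_G^*$. We divide by $\Delta$ and $\Delta^{\sn}$ in this sense.

Let $A=A_+\sqcup A_-$. Order $A$ with $A_+$ first, and let $B\subset{\rm GL}(R_A)$ be the corresponding Borel subgroup. It acts freely on the locus of $W_A$ where $b$ is injective on $R_{A_+}$ and $a$ maps onto $R_A/R_{A_+}$. The quotient $X(A_+,A_-)$ is smooth and compact. Indeed, it locally parametrizes an increasing flag ending in a subspace $U\subset\CC^n$ of dimension $|A_+|$ and a decreasing flag ending in $U'\subset\CC^m$ of codimension $|A_-|$, with $ba(U')\subset U$.

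For $\alpha\in H^*_{T_A}(W_A)$, let $\int_{A_+,A_-}\alpha$ be its integral over $X(A_+,A_-)$, multiplied by the sign of the chosen order. This does not depend on the order, because integration along a flag bundle is antisymmetric. For $\alpha\in H_G^*(W)$ and $\epsilon=(-1)^{r(r-1)/2}r!$ we have
\begin{equation}\label{e:weyl}
\int_{[r],\varnothing}\Delta\alpha=\epsilon\int_{X_+}\alpha,\qquad
\int_{\varnothing,[r]}\Delta\alpha=\epsilon\int_{X_-}\alpha .
\end{equation}

\begin{Lemma}\label{l:cross}
For $l\notin A$ and $\alpha\in H^*_{T_{A\cup l}}(W_{A\cup l})$,
\[
\int_{A_+\cup l,A_-}\alpha-\int_{A_+,A_-\cup l}\alpha
=\int_{A_+,A_-}\Res_{\lambda_l=0}\frac{\Delta_{A\cup l}}{\Delta_A}\,
\frac{\alpha|_{W_A}}{e(\lambda_l+E)\,e(-\lambda_l-F)} .
\]
\end{Lemma}
\begin{proof}
Reordering changes both sides by the same sign, so assume $A_+<l<A_-$. In $W_{A\cup l}$ take the locus where $b$ is injective on $R_{A_+}$ and $a$ maps onto $R_{A_-}$. Divide it by the kernel of the character $\lambda_l$ of the Borel subgroup. The result parametrizes two flags as above together with a factorization of $U'\to\CC^n/U$ through $R_l$.

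This is a smooth $\CC^*$-space whose two quotients are the spaces on the left. Its fixed locus is $X(A_+,A_-)$, with normal bundle $\Hom(R_l,E/U)\oplus\Hom(U',R_l)$. Compactify by adding the two quotients as divisors, and take the residue of the localization formula, as in \cite{Kal}.
\end{proof}

\begin{Lemma}\label{l:betti}
$\dim H^*(X_+)=\sum_J\dim H^*(X_J)$.
\end{Lemma}
\begin{proof}
Over $Y_k\setminus Y_{k-1}$, the spaces $X_+$ and $X_-^s$ are Grassmann bundles with fibers ${\rm Gr}(r-k,n-k)$ and ${\rm Gr}(s-k,m-k)$. Compute Poincar\'e polynomials stratum by stratum, using
\[
\binom{n-k}{r-k}_t=\sum_it^{i(m-r+i)}\binom\delta i_t\binom{m-k}{r-i-k}_t.\qedhere
\]
\end{proof}

\subsection{A compactification}
Let $\Wb$ be the quotient by ${\rm GL}(R)$ of the set of pairs $(w,\Lambda)\in W\times{\rm Gr}(r,R\oplus\CC^r)$ such that
\begin{equation}\label{e:stab}
\Lambda\cap\ker b=0,\qquad \im a+{\rm pr}_R\Lambda=R .
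\end{equation}
The group $G$ acts through $\CC^r$. Let $D_+$ and $D_-$ be the divisors where $\Lambda\to\CC^r$ and $\Lambda\to R$, respectively, degenerate. Their complement is $W$.

\begin{Lemma}\label{l:comp}
The variety $\Wb$ is smooth and projective, and has the following properties.
\begin{enumerate}
\item For a sufficiently ample class $\omega$ on $Y$, the classes $\omega+D_\pm$ are nef and $L=3\omega+D_++D_-$ is ample.
\item Modulo classes from $Y$, $c_1^G(\Wb)=\delta h+(r+\delta)D_++(r-\delta)D_-$.
\item The vector bundles $\Hom(R,\CC^r)\to X_+$ and $\Hom(\CC^r,R)\to X_-$ are invariant open subsets. Their loci of isomorphisms are $W^+$ and $W^-$.
\item $\Wb_A$ is a union of $T_C$-fixed components, with normal bundle $\bigoplus_{l\in C}(N^+\otimes R_l^\vee\oplus N^-\otimes R_l)$. Here $N^+$ and $N^-$ extend $E$ and $F^\vee$, with $c_1(N^+)=c_1(E)+D_+$ and $c_1(N^-)=-c_1(F)+D_-$.
\end{enumerate}
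\end{Lemma}
\begin{proof}
For the linearization $\cc O(D_++D_-)$, a one-parameter subgroup with a limit in $W$ has Hilbert--Mumford weight
\[
\sum_{k>0}\bigl(\dim R_{\ge k}-2\dim(\Lambda\cap R_{\ge k})\bigr)
+\sum_{k\le0}\bigl(2\operatorname{rk}(\Lambda\to R/R_{\ge k})-\dim R/R_{\ge k}\bigr).
\]
This is positive under \eqref{e:stab}. If \eqref{e:stab} fails, it is negative for $R_{>0}=\Lambda\cap\ker b$ or for $R_{\ge0}=\im a+{\rm pr}_R\Lambda$. So $\Wb$ is a GIT quotient, projective over $Y$, and $D_++D_-$ is relatively ample. If $g$ fixes a point, then $g-1$ kills $\im a$ and maps ${\rm pr}_R\Lambda$ into $\Lambda\cap\ker b$. Hence $g=1$, and $\Wb$ is smooth.

Locally over $Y$, $\Lambda$ is a subbundle of $\CC^n\oplus\CC^r$ and $(R\oplus\CC^r)/\Lambda$ is a quotient of $\CC^m\oplus\CC^r$. So $D_+$ and $D_-$ are relatively base point free, which gives (1). The open sets in (3) are those where $w\in W^+$ and $\Lambda$ is a graph over $R$, or $w\in W^-$ and $\Lambda$ is a graph over $\CC^r$. The embedding in (4) adds to $\Lambda$ the graph of the identity of $R_C$. The formulas in (2) and (4) are read off from
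\[
T\Wb=TW-\operatorname{End}R+\Hom(\Lambda,R+\CC^r-\Lambda).\qedhere
\]
\end{proof}

\subsection{Fourier--Mukai transforms}\label{s:FM}
Let $s=r-|J|$, and let $R'$ be the tautological bundle on $X_J$, with its maps $a'$ and $b'$. Let $\tilde W\to X_J$ be the space of factorizations $b'=b\chi$ with $\chi\colon R'\to\CC^s$. It maps to $W_s$ by $(\chi a',b)$; compare \cite{BCFMV}. Intrinsically, $\tilde W$ is the closure of $\{(w,g,gw)\}$ in $W_s^-\times\operatorname{End}\CC^s\times W_s$, divided by ${\rm GL}(R')$. It is a wall of type $(s,s,n)$ over $X_J$, and its negative quotient is $X_J$.

Let $\tilde X$ be the positive quotient of $\tilde W$, with tautological bundle $U_s$. Let $Z\to\tilde X$ be the bundle of flags $U_s\subset U_{s+1}\subset\dots\subset U_r\subset E$. There are natural maps $f_+\colon Z\to X_+$ and $f_-\colon Z\to X_J$. For $s=r$ we have $Z=X_+\times_YX_-$, as in \cite[Section~2.3]{PSW}.

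Write $J=\{j_{s+1}>\dots>j_r\}$ and define
\[
\FM_J=f_{-*}(\cc L_J\otimes f_+^*(-)),\qquad
\cc L_J=(\det U_s)^{r-s}\otimes\bigotimes_{l>s}(U_l/U_{l-1})^{r-l+\frac12-j_l}.
\]
The map $\tilde X\to X_J$ ramifies to order $n-s$ along $\det\chi=0$. The flag bundle has relative tangent class $\sum_{l>s}\Hom(U_l/U_{l-1},E/U_l)$. So, with $h'=c_1(R'^\vee)$, the class $\varkappa=2c_1(\cc L_J)+c_1(T_{f_-})$ is
\begin{equation}\label{e:kappa}
\varkappa=(n-r)h+2\sum_{l>s}j_l\lambda_l+(r-s)c_1(E)-(n-s)h' .
\end{equation}
Let $\hat A$ be the multiplicative class of $x/\sn x$, and put
\[
\UU_J^H\alpha=(2\pi\ii)^{\dim X_J-\dim Z}f_{-*}\bigl(e^{\pi\ii\varkappa}\hat A(T_{f_-})f_+^*\alpha\bigr),\qquad
\UU_J=\hat\Gamma_{X_J}\UU_J^H\hat\Gamma_{X_+}^{-1}.
\]
Grothendieck--Riemann--Roch gives $\UU_J\Psi=\Psi\,\FM_J$. When $\delta=0$, we restore $z$ by replacing $\UU$ with $z^{-\deg}\UU z^{\deg}$.

\section{Gromov--Witten theory and $I$-functions}

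Let $X$ be smooth and projective, possibly with a torus action. Odd classes obey the Koszul sign rule. The fundamental solution is defined by
\[
(M_X(\tau)\alpha,\alpha')=(\alpha,\alpha')+\sum_{\gamma,k}\frac{\bQ^\gamma}{k!}
\Bigl\langle\alpha,\tau,\dots,\tau,\frac{\alpha'}{z-\psi}\Bigr\rangle_{0,k+2,\gamma}.
\]
It satisfies $z\partial_\alpha M=M\circ(\alpha\star)$ and is \emph{unitary}: $M(z)M(-z)^*=1$. For $c\in H^0\oplus H^2$ we have $M(\tau+c,\bQ)=e^{c/z}M(\tau,\bQ e^c)$. We take this as a definition when $c$ is not a formal parameter. We set $\deg z=\deg\tau=1$ and $\deg\bQ^\gamma=c_1\cdot\gamma$.

\subsection{Frames and saddle-point integrals}
Let the coefficient ring be complete with respect to an ideal $\mathfrak m$. A class is \emph{small} if it lies in $H^{>0}$ modulo $\mathfrak m$.

A \emph{frame} for $X$ is an operator $M_X(\tau)\Theta$, where $\Theta$ maps a module with a distinguished vector $1$ to $H^*(X)[\![z]\!]$, and $\Theta1|_{z=0}$ is an invertible scalar plus a small class. The operator determines its \emph{base point} $\tau$ and $\Theta$ order by order, because moving $\tau$ by $\epsilon$ creates the pole $\epsilon\star\Theta1/z$.

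A frame $M_{X'}(\tau'(\tau))\Theta'(\tau)$ with source $H^*(X)$ is \emph{flat} if it solves the differential equation of $M_X(\tau)$. Then $\Theta'$ intertwines the quantum connections, and setting $z=0$ shows that $d\tau'$ is multiplicative. Its \emph{composite} with $M_X(\tau)\Theta$ is $M_{X'}(\tau'(\tau))\Theta'\Theta$.

\begin{Lemma}[compare {\cite[Lemma 2.7]{IK}}]\label{l:saddle}
Let $M_X(u+\tau)\Theta$ be a frame that depends on formal variables $\eta_1,\dots,\eta_k$. Suppose that $u$ is a scalar with a non-degenerate critical point at $\eta=0$, that the derivatives of $\tau$ are small, and that $\bQ^\gamma\in\mathfrak m$ whenever $c_1\cdot\gamma>0$. Then the saddle-point expansion of $\int M_X(u+\tau)\Theta\,d\eta/z^{k/2}$ is a frame. It is computed from the quantum product alone, and it commutes with composition by flat frames.
\end{Lemma}
\begin{proof}
By the Morse lemma we may assume $u=u(0)-\frac12\sum\eta_i^2$. Up to a constant and the factor $e^{u(0)/z}$, the expansion is the value of $\exp(\frac{\sigma z}2\sum\partial_i^2)M_X(\tau)\Theta$ at $\sigma=1$ and $\eta=0$. This heat flow is solved by
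\begin{equation}\label{e:HJ}
\partial_\sigma\tau=\tfrac12\sum\partial_i\tau\star\partial_i\tau,\qquad
(z\partial_\sigma+\partial_\sigma\tau\star)\Theta=\tfrac12\sum(z\partial_i+\partial_i\tau\star)^2\Theta .
\end{equation}
In the second equation the terms without a factor $z$ cancel. Modulo $\mathfrak m$, the quantum product and its derivatives do not lower degrees. So each derivative in $\sigma$ contributes a small factor or a factor $z$, and the Taylor series converge at $\sigma=1$. Flat frames preserve \eqref{e:HJ}.
\end{proof}

We use the usual rules for saddle-point expansions: change of variables, Fubini's theorem, Fourier inversion, and the freedom to move a topologically nilpotent scalar between $u$ and $\tau$.

\subsection{Localization}
Let $\Omega_{X,\tau}$ be the cohomological field theory obtained by pushing Gromov--Witten classes, with any number of extra insertions $\tau$, forward to $\overline M_{g,k}$. We identify classes that have the same integrals against all monomials in the $\psi$-classes. Thus $\Omega_{X,\tau}$ is equivalent to $\cc A_{X,\tau}$.

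Givental's action has two parts. A unitary isomorphism $\Theta$ acts by a finite sum over stable graphs, with $\Theta(-\psi)^{-1}$ on the legs and $(1-\Theta(-\psi)^{-1}\Theta(-\psi')^{-1*})/(\psi+\psi')$ on the edges. A translation adds forgotten markings with a given insertion. For $v(z)$ with leading scalar $c$, let $\Omega^{[v]}$ be the translation of $\Omega$ by $\psi(1-v(-\psi)/c)$, multiplied by $c^{2-2g-k}$. The equation $\hat\Theta\cc A_{X',\theta}=\cc A_{X,\tau}$ means
\begin{equation}\label{e:quant}
\Theta\,\Omega_{X',\theta}=\Omega_{X,\tau}^{[\Theta1]} .
\end{equation}
If $X$ is disconnected, the right side is the direct sum over its components.

Graph sums and translations are group actions, and $\Theta$ carries translation by $\mathbf t(\psi)$ to translation by $\Theta(-\psi)\mathbf t(\psi)$ \cite[Section 2]{PPZ}. The proofs only need $\mathbf t$ to be divisible by $\psi$ and the sums to converge.

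\begin{Definition}
A frame $M_X(\tau)\Theta$ with source $H^*(X')$ \emph{splits} at $\theta$ if, for some constant $c\ne0$, the map $c\Theta$ extends to a unitary isomorphism $(c\Theta,\Theta'')$ that takes $\Omega_{X',\theta}$ to a direct sum $\Omega^{[c\Theta1]}_{X,\tau}\oplus\Omega''$.
\end{Definition}

If $c^2\Theta(z)\Theta(-z)^*=1$, then an extension exists over the same ring, and any two differ by a unitary map of the second summand. This and the group law give two rules.
\begin{itemize}
\item[(S1)] Splitting is a system of identities among coefficients, so it can be checked after an injective change of coefficient ring.
\item[(S2)] Suppose $\Theta_1$ splits and the translation defined by $\Theta_11$ converges. Then $\Theta_2$ splits if and only if $\Theta_2\Theta_1$ does.
\end{itemize}

Let
\[
\Gamma_z(\nu)=\sqrt{2\pi/\nu}\,\exp\Bigl(\frac{\nu\log\nu-\nu}z+\sum_{k\ge1}\frac{B_{2k}}{2k(2k-1)}\frac{z^{2k-1}}{\nu^{2k-1}}\Bigr)
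\]
be Stirling's series. It satisfies $\Gamma_z(\nu+z)=\nu\Gamma_z(\nu)$, and $\Gamma_z(-\nu)\Gamma_z(z+\nu)$ is a constant times $e^{\pm\pi\ii\nu/z}$.

\begin{Proposition}\label{p:loc}
Let a torus $T'\times T''$ act on a smooth projective variety $X$. Let $P$ be a $T''$-fixed component with normal bundle $N$. Invert the parameters of $T''$, treat those of $T'$ as formal, and expand at $z=0$. Then $\Gamma_z(z+N)^{-1}M_X(\theta)|_P$ is a flat frame for $P$ that splits at $\theta$.
\end{Proposition}
\begin{proof}
This is the argument of \cite{Gi,Brown,CGT}. We repeat it because our one-dimensional orbits are not isolated. The superscript ${\rm tw}$ refers to the theory of $X^{T''}$ twisted by the inverse Euler class of its normal bundle.

Consider a fixed stable map that contributes to $\Omega_{X,\theta}$. Call a connected component of the preimage of $X^{T''}$ a vertex if it is not contracted in $\overline M_{g,k}$. A component that does not map to $X^{T''}$ is rational with at most two special points. So the rest of the curve consists of rational trees. Each is a tail (one attaching node), a leg (one node and one of the $k$ markings) or an edge (two nodes). Markings on a vertex count as trivial tails or legs.

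The attaching nodes have non-zero weight. They are therefore not smoothed in the fixed locus, and the localization formula \cite{GP} factors along them. Hence $\Omega_{X,\theta}$ is a sum over stable graphs whose vertices are twisted descendant classes. The insertions are the sums $\mathbf t(\psi)$, $\mathbf l(\psi)$ and $\mathbf e(\psi,\psi')$ over all tails, legs and edges. They do not depend on $g$ or $k$.

For a series $\mathbf x$, put $\bar{\mathbf x}(-z)=[M^{\rm tw}(\tau)^{-1}\mathbf x(-z)]_+$. Choose $\tau$ so that $\overline{\mathbf t-\tau}$ has no constant term. The ancestor--descendant relation \cite[Appendix 2]{CG} turns each vertex into $\Omega^{\rm tw}_\tau$, translated by $\overline{\mathbf t-\tau}$, with insertions $\bar{\mathbf l}$ and $\bar{\mathbf e}$.

To find these series, decompose in the same way the genus zero invariants with one or two insertions $1/(z-\psi)$. Each such marking lies either at the end of a tail, leg or edge, or on a curve in $X^{T''}$. The twisted two-point functions at $\mathbf t$ and at $\tau$ agree, and in each theory the two-point function is $(M(z)M(z')^*-1)/(z+z')$. With $\Theta(z)=\bar{\mathbf l}(-z)$ we obtain
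\[
M_X(\theta)=M^{\rm tw}(\tau)\Theta,\quad
\overline{\mathbf t-\tau}=\psi(1-\Theta(-\psi)1),\quad
\bar{\mathbf e}=\frac{1-\Theta(-\psi)\Theta(-\psi')^*}{\psi+\psi'} .
\]
So $\Theta$ is unitary, and it takes $\Omega_{X,\theta}$ to $\Omega_\tau^{{\rm tw},[\Theta1]}$, a direct sum over the fixed components.

Finally, normalize multiplication by $\Gamma_z(z+N)^{-1}$ to be unitary. Quantum Riemann--Roch \cite[Theorem 1]{CG} says that its quantization takes the twisted total descendant potential of $P$ to the untwisted one, up to a constant. By the ancestor--descendant relation, $\Gamma_z(z+N)^{-1}M_P^{\rm tw}(\tau)$ is a frame that splits. Now apply (S2).
\end{proof}

\subsection{$I$-functions}
Let $P\subset\Wb$ be a $T$-fixed component with normal Chern roots $\nu$. For $d\in\ZZ^r=H_2^T(pt)$, let $\sigma_P(d)\in H_2^T(\Wb)$ be the image of $d$ at a point of $P$. The shift operator is
\[
(\cc S_df)|_P=\bQ^{\sigma_P(d)}\prod_\nu\frac{\prod_{c\le0}(\nu+cz)}{\prod_{c\le\nu\cdot d}(\nu+cz)}\;f|_P(\lambda+dz).
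\]
For $d\in\ZZ^C$, the same formula holds on $T_C$-fixed components. By \cite[Theorem 3.14]{IriShift}, $\cc S_d$ preserves $M_{\Wb}(\theta)H_T^*(\Wb)[z][\![\bQ,\theta]\!]$ up to a monomial in $\bQ$. So if $f$ is in this module, the coefficients $f_{\hat\beta}$ of $\cc S_df=\sum f_{\hat\beta}\bQ^{\hat\beta}$ are non-localized classes.

Let $\theta$ be a formal general point of $H_G^*(\Wb)$, and write $|d|=\sum d_l$. For Weyl-invariant $f$ define
\[
\mathsf F_\pm(f)=\frac1\Delta\sum_{d\in\ZZ^r}(-1)^{(r-1)|d|}\cc S_d(\Delta f)|_{W^\pm},\qquad
I_\pm(\theta)=\mathsf F_\pm\circ M_{\Wb}(\theta),
\]
where the classes $\hat\beta$ are mapped to $H_2^G(\Wb)$. Thus $I_\pm$ is an operator from $H_G^*(\Wb)$ to $H^*(X_\pm)$. By the next lemma, each of its coefficients is a finite sum.

\begin{Lemma}\label{l:supp}
We have $f_{\hat\beta}|_W=0$ unless $(\omega+D_\pm)\cdot\hat\beta\ge0$ for both signs. There is a constant $N_0$ such that $f_{\hat\beta}$ vanishes on $\{b_l\ne0\}$ if $d_l<-N_0L\cdot\hat\beta$, and on $\{a_l\ne0\}$ if $d_l>N_0L\cdot\hat\beta$.
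\end{Lemma}
\begin{proof}
Let $L'$ be an ample $T$-equivariant class with $L'\cdot\hat\beta<0$. If $f_{\hat\beta}|_P\ne0$, then $\hat\beta-\sigma_P(d)$ is effective, so $L'\cdot\sigma_P(d)<0$. For one of the two Bia{\l}ynicki-Birula decompositions of the cocharacter $d$, the strata with $L'\cdot\sigma_P(d)\ge0$ form an open set. This set contains all $L'$-semistable points, and its equivariant cohomology injects into that of its fixed locus. So $f_{\hat\beta}$ vanishes on the $L'$-semistable locus.

For $L'=L+k(\omega+D_\pm)$ this locus contains $W$, and we let $k\to\infty$. For $L'=N_0L+\lambda_l$ with $N_0$ large, it contains $\{b_l\ne0\}$. Indeed, near each such point there is a non-vanishing semi-invariant of weight $\lambda_l$, which extends to $\Wb$ after twisting by $N_0L$. Similarly $N_0L-\lambda_l$ handles $\{a_l\ne0\}$.
\end{proof}

\begin{Lemma}\label{l:poles}
Let $P$ be a $T_C$-fixed component whose normal weights are among the $\pm\lambda_l$. Let $f$ be a coefficient of $M_{\Wb}(\theta)v$ at $z=1$, and discard the classes of high degree in $H^*_{T_A}(P)$. Then $p=f|_P\prod_\nu\prod_{c=1}^k(\nu+c)$ is a polynomial in $\lambda_C$ for $k\gg0$.
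\end{Lemma}
\begin{proof}
At a marking that maps to $P$, the weight of $\psi$ on a fixed stable map is $0$ or $\pm\lambda_l/c$, with $c$ a positive integer. So $f|_P$ is rational, with poles on finitely many hyperplanes $\lambda_l\in\ZZ$.

Regularity of $\cc S_df$ at the origin says that $f|_P/\prod\Gamma(1+\nu)$ is regular at $\lambda_C=d$. Every polar hyperplane contains a lattice point, so this function is entire. Multiplying it by $\prod\Gamma(1+k+\nu)$ gives $p$. Hence $p$ has poles only where some $|\lambda_l|>k$, and for large $k$ it has none.
\end{proof}

We will specialize $\bQ^{\hat\beta}$ to $Q^\beta x_+^{D_+\cdot\hat\beta}x_-^{D_-\cdot\hat\beta}q^{|d|}$. By Lemma~\ref{l:comp}, this is homogeneous with $\deg q=\delta$ and $\deg x_\pm=r\pm\delta$. Curves in $X_+$ and $X_J$ carry no power of $x_\pm$. Let $\mathfrak n$ be the ideal generated by $\theta$ and the monomials of positive $L$-degree. By Lemma~\ref{l:supp}, only finitely many monomials in $Q$ and $x_\pm$ occur in each $L$-degree.

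\begin{Definition}\label{d:adm}
A family $(K_d)_{d\in\ZZ^r}$ in the completion of $H_T^*(W)$ is \emph{admissible} if it is anti-invariant under the Weyl group and satisfies the following conditions.
\begin{enumerate}
\item For some $k_0$, the class $K_d$ vanishes on $\{b_l\ne0\}$ if $d_l<-k_0$, and on $\{a_l\ne0\}$ if $d_l>k_0$.
\item For every $A$ and $d_A$, up to any given degree in $H^*_{T_A}(W_A)$, we have $K_d|_{W_A}=K_{d_A}(\lambda_C+d_C)$, where
\[
K_{d_A}(u)=p(u)\Big/\prod_{l\in C}\Gamma(1+k+u_l+E)\Gamma(1+k-u_l-F)
\]
for some integer $k$ and some polynomial $p$.
\end{enumerate}
For such a family, put $H_\pm=(\Delta^{\sn})^{-1}\sum_d(-1)^{(r-1)|d|}q^{h+|d|}K_d|_{W^\pm}$.
\end{Definition}

Fix $v\in H_G^*(\Wb)$ and a monomial in $Q,x_\pm,\theta$. Let $q^{|d|}K_d$ be its coefficient in $\cc S_d(\Delta M_{\Wb}(\theta)v)|_W/\hat\Gamma_W$ at $z=1$. This family is admissible. Condition (1) is Lemma~\ref{l:supp}. Condition (2) is Lemma~\ref{l:poles} applied after $\cc S_{d_A}$, because $\cc S_{d_C}$ does not change the exponents of $Q$ and $x_\pm$ on $\Wb_A$. Since $\hat\Gamma_{X_\pm}=\hat\Gamma_W\Delta^{\sn}/\Delta$,
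\begin{equation}\label{e:IH}
\text{the corresponding coefficient of $q^hI_\pm v$ is $\hat\Gamma_{X_\pm}H_\pm$.}
\end{equation}

For $\delta>0$ and $s=r-|J|$, we also define
\begin{equation}\label{e:F}
\cc F_J(f)=\int f|_{\Wb_s}\prod_{l>s}e^{\pi\ii c_1(N^+)/z}\,y_{j_l}^{\delta\lambda_l/z}\,
\frac{\Gamma_z(-\lambda_l-N^+)}{\Gamma_z(z-\lambda_l+N^-)}\,\frac{d\lambda_l}{\sqrt z},
\end{equation}
expanded at the saddle point $\lambda_l=-y_{j_l}$. The same formula applies to any fixed component whose normal bundle has this shape.

By Lemma~\ref{l:poles}, the expansion of $M_{\Wb}(\theta)|_{\Wb_s}$ at $z=0$ has only powers of the $\lambda_l$ in its denominators. Also, $\Delta/\Delta_{[s]}$ is non-zero at the saddle point. So, by Proposition~\ref{p:loc} and Lemma~\ref{l:saddle}, $\cc F_J((\Delta/\Delta_{[s]})M_{\Wb}(\theta))$ is a Weyl-invariant frame for $\Wb_s$. Modulo $(\bQ,\theta)$, its base point is
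\begin{equation}\label{e:base}
-\sum_{j\in J}\bigl(\delta y_j+c_1(N^+\oplus N^-)\log y_j-\pi\ii c_1(N^+)\bigr)+O(y^{-1}).
\end{equation}

\section{Analytic continuation}

In this section we allow $r=n$.

\subsection{One variable}
Let $\Xi(u)=u^i\,\Gamma(-k-u-E)/\Gamma(1+k-u-F)$, with all Chern roots nilpotent. The following lemma is classical, and we recall its proof in Appendix~\ref{app}.

\begin{Lemma}\label{l:one}\leavevmode
\begin{enumerate}
\item Let $R'$ have rank $s$, let $|\rho|\le(s-1)/2$, and put
\[
c_d=\Res_{u=d}e^{(\zeta+2\pi\ii\rho)u}\,\Xi(u)/\sn(-u-R').
\]
Then $\sum_{d\ge0}c_d$ converges for small $q$ and extends holomorphically to $|\Imm\zeta|<\pi(1+\delta/2)$. There it is asymptotic to $-\sum_{d<0}c_d$ as $q\to\infty$. If $\delta=0$, the two are equal for $|q|>1$.
\item Let $\delta>0$ and $|\Imm\log y_j|<\pi$. Up to a constant factor independent of $\Xi$, the sum $\sum_d\Res_{u=d}y_j^{\delta u}\Xi(u)$ is asymptotic to the saddle-point expansion of $\int y_j^{\delta u}\Xi(u)\,du$ at $u=-y_j$.
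\end{enumerate}
\end{Lemma}

If $0<\Imm\zeta<\pi$, then (1) applies, and (2) applies to every $j\in\cc J$.

\subsection{Admissible families}
Let $(K_d)$ be admissible, let $C=\{s+1,\dots,r\}$, and put $\log q'=\log q-\pi\ii|J|$. For $d'\in\ZZ^s$, let $\cc I_{d'}$ be the asymptotic series that Lemma~\ref{l:one}(2) gives for
\[
\sum_{d_C}\Res_{u=d_C}K_{d'}(u)\prod_{l>s}\frac{y_{j_l}^{\delta u_l}}{\sn(u_l+E)} .
\]
Define
\[
H_J=\frac{e^{\pi\ii|J|c_1(E)}}{\Delta^{\sn}_{[s]}}\sum_{d'}(-1)^{(s-1)|d'|}(q')^{h+|d'|}\,\cc I_{d'}|_{W_s^-}.
\]
In particular $H_\varnothing=H_-$.

\begin{Proposition}\label{p:MB}
If $\delta=0$, then $H_\pm$ converge near $q^{\pm1}=0$, and $\UU^H_\varnothing H_+$ continues to $H_-$ along $|\Imm\zeta|<\pi$. If $\delta>0$ and $0<\Imm\zeta<\pi$, then
\[
\UU_J^HH_+\sim(2\pi\ii)^{\dim X_J-\dim Z}H_J .
\]
\end{Proposition}
\begin{proof}
The locus $\{a_l=0\text{ for }l>s\}$ retracts onto $W_s$. So the pullback to $Z$ of a class on $W$ depends only on its restriction to $W_s$. Multiplying by $\hat A(T_{Z/\tilde X})$ and integrating along $Z\to\tilde X$ is the operation
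\[
\Res_{\lambda_C=0}\ \frac{\Delta^{\sn}}{\Delta^{\sn}_{[s]}}\,\frac{(-)}{\prod_{l>s}\sn(\lambda_l+E)} .
\]
Fix $\alpha\in H^*(X_J)$, and define classes on $\tilde W$ by
\[
\Phi_d=\alpha\,\hat A(T\tilde W-TX_J)\,\frac{\Delta^{\sn}_{[s]}}{\Delta_{[s]}}
\Res_{\lambda_C=0}\frac{(-1)^{(r-1)|d|}q^{h+|d|}e^{\pi\ii\varkappa}K_d|_{W_s}}{\prod_{l>s}\sn(\lambda_l+E)} .
\]
Note that $\hat A(-\operatorname{End}\CC^s)=(\Delta^{\sn}_{[s]}/\Delta_{[s]})^2$. By \eqref{e:weyl}, the sum $\sum_d\int_{[s],\varnothing}\Phi_d$ is a constant times $\int\alpha\,\UU_J^HH_+$. By \eqref{e:kappa}, the sum $\sum_d\int_{\varnothing,[s]}\Phi_d$ gives the asserted right side with the same constant, once the sums over $d_C$ are expanded. We compare these two sums.

Fix $d$, and write $[s]=S_<\sqcup S_\ge$ according to whether $d_l<0$ or $d_l\ge0$. For $[s]=A\sqcup A_0$, put
\[
\Phi_d^{A_0}=\Res_{\lambda_{A_0}=0}\frac{\Delta_{[s]}}{\Delta_A}\,
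\frac{\Phi_d|_{\tilde W_A}}{\prod_{l\in A_0}e(\lambda_l+E)e(-\lambda_l-R')} .
\]
Repeated use of Lemma~\ref{l:cross} on $\tilde W$ gives
\begin{align*}
\int_{[s],\varnothing}\Phi_d&=\sum_{A_0\subset S_\ge}\int_{S_<,\,S_\ge\setminus A_0}\Phi_d^{A_0},\\
\int_{\varnothing,[s]}\Phi_d&=\sum_{A_0\subset S_<}(-1)^{|A_0|}\int_{S_<\setminus A_0,\,S_\ge}\Phi_d^{A_0}.
\end{align*}
Sum over $d$. In both lines, group the terms $\int_{A_+,A_-}\Phi_d^{A_0}$ by the partition $[s]=A_+\sqcup A_-\sqcup A_0$ and by $d_A$. In both, $d_l<0$ on $A_+$ and $d_l\ge0$ on $A_-$. On the domain of integration we have $b_l\ne0$ for $l\in A_+$ and $a_l\ne0$ for $l\in A_-$. By Definition~\ref{d:adm}(1), only finitely many groups are non-zero. Within a group, the only difference between the two lines is that each $l\in A_0$ carries $\sum_{d_l\ge0}$ in the first and $-\sum_{d_l<0}$ in the second.

Now apply Definition~\ref{d:adm}(2) to $A$. The class $\hat A$ turns the Euler classes in $\Phi_d^{A_0}$ into $\sn(\lambda_l+E)\sn(-\lambda_l-R')$. In each $\lambda_l$, the function $\Delta^{\sn}_{[s]}$ is a combination of the $e^{2\pi\ii\rho\lambda_l}$ with $\rho\in\frac{s-1}2+\ZZ$ and $|\rho|\le\frac{s-1}2$. So the trigonometric factors in the variables $l\in A_0$ and $l>s$ are, respectively,
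\[
\frac{e^{\pi\ii(n-r+2\rho)\lambda_l}}{\sn(\lambda_l+E)\sn(-\lambda_l-R')}
\qquad\text{and}\qquad
\frac{e^{\pi\ii(n-r+2j_l)\lambda_l}}{\sn(\lambda_l+E)} .
\]
Both change by $(-1)^{r-1}$ under $\lambda_l\mapsto\lambda_l+1$. They therefore absorb the sign $(-1)^{(r-1)d_l}$ when we substitute $u_l=\lambda_l+d_l$. By the reflection formula, each group is a finite combination of products of powers of $q$ and $\log q$ with the series of Lemma~\ref{l:one}. Those of part (1) occur for $l\in A_0$, and those of part (2) for $l>s$. The lemma completes the proof.
\end{proof}

\section{Grassmann flips in genus zero}

\subsection{A mirror theorem}
Let $w_\pm=\bQ^{\sigma_{X_\pm}(\mp e_1)}$, where $X_\pm\subset\Wb$ are the zero sections in Lemma~\ref{l:comp}(3). These monomials have degree $r$ and specialize to $x_\pm q^{\mp1}$.

\begin{Proposition}\label{p:mirror}
The operator $I_\pm(\theta)$ is a flat frame $M_{X_\pm}(\tau_\pm(\theta))\Theta_\pm(\theta)$, where curve classes are mapped to $H_2^G(\Wb)$. Over $\CC[w_\pm^{\pm1/2r}][\![\bQ,\theta]\!]$ it is a saddle-point integral
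\begin{equation}\label{e:corner}
I_\pm(\theta)=c\int\Delta(\lambda)\,\mathbb M_\pm(\lambda)\,d\lambda/z^{r/2}.
\end{equation}
Here $c\ne0$ is a constant, and $\mathbb M_\pm$ is the frame of Proposition~\ref{p:loc} for $X_\pm\subset\Wb$, up to a shift of its base point in $H^0\oplus H^2$. At the saddle point, the $\lambda_l$ are the distinct $r$th roots of a constant times $w_\pm$.
\end{Proposition}
\begin{proof}
The two signs are exchanged by dualizing $R$, and the inequality $m\le n$ plays no role. So we treat $X=X_-$ and $w=w_-$. The open set $W'=\Hom(\CC^r,R)$ is a wall of type $(r,0,r)$ over $X$, with $W'^+=W^-$. For this wall, $E$ is the tautological bundle and $w$ plays the role of $q$.

Take a coefficient of $\Delta M_{\Wb}(\theta)v$ with respect to $\bQ$ and $\theta$. By Lemma~\ref{l:poles}, its restriction to $W'$, divided by $\hat\Gamma_{W'}$, is $p(\lambda)/\prod_l\Gamma(1+k+\lambda_l+E)$ for an antisymmetric polynomial $p$. Its shifts form an admissible family on $W'$.

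Let $\varepsilon_l$ be the Chern roots of $E$, and let $\vartheta=w\partial_w$. Then $\Delta^{\sn}H_+$ is a combination of determinants $\det(\vartheta^{k_i}\varphi_l)$, where the $\varphi_l$ are the Frobenius solutions of
\[
\prod_l(\vartheta+k+\varepsilon_l)\varphi=(-1)^{r-1}w\varphi .
\]
Each determinant is the Wronskian times a polynomial in $w$ and the $\varepsilon_l$. By Abel's formula, the Wronskian is a constant times $w^{h-rk}$, with an extra factor $e^w$ if $r=1$. So every coefficient of $I_-$ is a Laurent polynomial in $w$, times $e^w$ if $r=1$. For the constant term of $I_-1$ this polynomial is $1$.

Apply Proposition~\ref{p:MB} to $W'$ with $J=\cc J$ and $s=0$. Here $f_+=f_-$ is a flag bundle and $\cc L_J$ is a power of $\det E$. So $\UU_J$ is multiplication by $e^{c'h}$ for a constant $c'$. A Laurent polynomial equals its asymptotic expansion, so
\[
e^{c'h/z}w^{h/z}I_-=c\,\cc F_{\cc J}(\Delta M_{\Wb}(\theta)).
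\]
The right side is a frame by Lemma~\ref{l:saddle}. Comparing constant terms shows that the $H^2$-part of its base point is $(c'+\log w)h$ modulo $(\bQ,\theta)$. By the divisor equation, $I_-$ is a frame with Novikov variables $\bQ^\gamma w^{h\cdot\gamma}$. This monomial is the image of $\gamma$ in $H_2^G(\Wb)$. We have proved \eqref{e:corner}.

The recursion that determines $\tau_-$ and $\Theta_-$ shows that they are supported on the monoid generated by the support of $I_-$ and the curve classes of $X$. By Lemma~\ref{l:supp}, for $N_1\gg0$ the class $N_1L-h$ is positive on the non-zero elements of this monoid, with finitely many in each degree. So the factorization also holds in the completion by this degree, where $I_-$ was defined.
\end{proof}

Now assume $r<n$. Modulo $\mathfrak n$, the terms of $I_+1$ with $d\ne0$ have $|d|>0$ and vanish on $W^+\cap W^-$, by Lemma~\ref{l:supp}. The complement of this set has codimension at least $m-r+1$. By homogeneity these terms are $O(z^{-(n-r+1)})$. Hence
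\begin{equation}\label{e:init}
\tau_+\equiv0,\qquad\Theta_+1\equiv1\pmod{\mathfrak n}.
\end{equation}
If $\delta=0$, the same holds for $I_-$.

The restriction $H_G^*(\Wb)\to H^*(X_+)$ is onto, because the target is pure. Let $\iota$ be a homogeneous section. Modulo $\mathfrak n$, both $\Theta_+\iota$ and $d\tau_+\circ\iota$ are $1+O(q)$.

\subsection{Flops}
\begin{Theorem}\label{t:flop}
If $\delta=0$, then \eqref{e:flop} holds and $\UU$ is symplectic. Moreover $\cc G\tau_+$ and $\cc G\Theta_+$ continue to $\tau_-$ and $\Theta_-$.
\end{Theorem}
\begin{proof}
The maps $X_\pm\to Y$ are small, so the diagonal is the only component of top dimension of $X_\pm\times_YX_\pm$. Hence $\cc G=f_{-*}f_+^*$ is an isometry. By its definition, $\UU=\cc G+O(z^{-1})$. Both maps are the identity away from codimension two, so $\cc Gh=h$ and $\UU1=1+O(z^{-2})$.

By \eqref{e:IH} and Proposition~\ref{p:MB}, the operator $q^{h/z}I_+$ continues to $\UU^{-1}q^{h/z}I_-$. The square matrix $q^{h/z}I_+\iota$ has Birkhoff factors $q^{h/z}M_{X_+}(\tau_+)$ and $\Theta_+\iota$. By homogeneity, this factorization is a block Gauss decomposition modulo $\mathfrak n$, and its higher terms solve linear equations. So the factors continue meromorphically along the strip. Near $q=\infty$ we have the Birkhoff factorization
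\[
\bigl(\UU^{-1}q^{h/z}M_{X_-}(\tau_-)\cc G\bigr)\bigl(\cc G^{-1}\Theta_-\iota\bigr),
\]
and by uniqueness the two agree. Applying the first factors to $1$ gives $\tau_-=\cc G\tau_+$. Restrict $\theta$ to the image of $\iota$ and invert $\tau_+$ to obtain \eqref{e:flop}. All the other factors in \eqref{e:flop} are unitary, so $\UU$ is too.
\end{proof}

\subsection{Flips}
Let $\delta>0$. Using $\mathsf F_-$ for the wall $W_s$, define
\begin{equation}\label{e:IJ}
I_J(\theta)=e^{-\pi\ii|J|h/z}\,\mathsf F_-\cc F_J\bigl((\Delta/\Delta_{[s]})M_{\Wb}(\theta)\bigr)\big|_{q\mapsto q'} .
\end{equation}

\begin{Theorem}\label{t:flip}
There is a flat frame $M_{X_J}(\tau_J)\Theta_J$ over $\CC[y^{\pm1/2}][\![Q,\tau]\!]$ that satisfies \eqref{e:flip}. Its composite with $I_+$ is a constant multiple of $I_J$.
\end{Theorem}
\begin{proof}
Substitute the base point of the frame $\cc F_J(\cdots)$ into Proposition~\ref{p:mirror} for $W_s$. The $H^2$-part of \eqref{e:base} rescales each $\bQ^{\hat\beta}$ by a constant and a power of $y$. This power is bounded once the exponents of $Q$ and $x_\pm$ are fixed, because $E$ and $F$ come from $Y_s$. The rest of the base point is a scalar plus a class that is $O(y^{-1})$ modulo $\mathfrak n$. So the substitution converges. Thus $I_J$ is a frame, with base point $\tau_J^\circ+O(y^{-1})$ modulo $\mathfrak n$.

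For $d'\in\ZZ^s$ we have $\cc S_{d'}\cc F_J=\cc F_J\cc S_{d'}$. To see this, restrict to a $T$-fixed component of $\Wb_s$. Each linear factor of a denominator there involves at most one $\lambda_l$ with $l>s$. So the expansion in $y^{-1}$ has coefficients that are rational in $\lambda_1,\dots,\lambda_s$, and it can be shifted termwise. By $\Gamma_z(\nu+z)=\nu\Gamma_z(\nu)$, shifting the kernel of \eqref{e:F} produces the factors of $\cc S_{d'}$ normal to $\Wb_s$. The term $e^{\pi\ii c_1(N^+)/z}$ cancels the signs.

On $W_s$, the reflection formula identifies the integrands of $\cc F_J$ and of $e^{\pi\ii|J|c_1(E)}\hat\Gamma_{W_s}\cc I_{d'}$. So the coefficients of $q^hI_J$ are the series $\hat\Gamma_{X_J}H_J$, up to one non-zero constant. We absorb all constants into $I_J$. Then \eqref{e:IH} and Proposition~\ref{p:MB} give
\begin{equation}\label{e:asym}
\UU_J\,q^hM_{X_+}(\tau_+)\Theta_+\sim q^hI_J .
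\end{equation}

Since $\deg q>0$, the coefficients of $\tau_+$ and $\Theta_+$ are Laurent polynomials in $q$. Modulo $\mathfrak n$, the determinants of $\Theta_+\iota$ and $d\tau_+\circ\iota$ have degree zero, and so they equal $1$. Using \eqref{e:init}, we can therefore invert $\tau_+\circ\iota$ and $\Theta_+\iota$ with Laurent polynomial coefficients. This turns \eqref{e:asym} into \eqref{e:flip}.

The left side of \eqref{e:flip} does not involve $x_\pm$. Asymptotic expansions are unique, and so are the factors of a frame. Hence $\tau_J$ and $\Theta_J$ do not involve $x_\pm$ either. The same uniqueness, applied to \eqref{e:asym}, gives the last claim. Flatness follows by differentiating \eqref{e:flip}.
\end{proof}

\section{Grassmann flips in higher genus}

\subsection{Splitting}
\begin{Proposition}\label{p:split}
If $\delta>0$, the frame $M_{X_J}(\tau_J)\Theta_J$ splits at $\tau$.
\end{Proposition}
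\begin{proof}
The variables $\xi_\pm=w_\pm/y^r$ have degree zero. Let $\kk$ be the fraction field of $\kk_0=\CC[\xi_+][\![\xi_-]\!]$. It embeds in both
\[
\kk_-=\CC(\!(\xi_-)\!)(\!(\xi_+)\!)\qquad\text{and}\qquad
\kk_+=\CC(\!(\xi_+^{-1})\!)(\!(\xi_-)\!).
\]
We pass to finite extensions without comment. ``Over $\kk$'' means with coefficients in $\kk[y^{\pm1/2}][\![Q,\theta]\!]$, with $\mathfrak m=(Q,\theta)$.

\emph{Step 1: a frame over $\kk$.}
Let $p=(p_1,\dots,p_r)$ be the power sums of the $\lambda_l$. Put $I(t)=I_J(\theta+t\cdot p)$, with $t$ formal.

Fix a monomial in $Q$, $x_-$ and $\theta$, with $Q$-exponent $\beta$. By \eqref{e:corner} and Lemmas~\ref{l:comp}(1) and~\ref{l:supp}, its coefficients in $\tau_+$ and $\Theta_+$ involve only monomials $w_+^iq^{i'}$ with $i,i'\ge-\omega\cdot\beta$. By homogeneity, finitely many of these occur. Homogeneity and \eqref{e:init} also show that $\tau_+$ is a scalar modulo $(Q,x_-,\theta)$. So by Theorem~\ref{t:flip}, the factors of the frame $I(t)$ are defined over $\kk$. Modulo $(Q,\theta,t)$, the $H^2$-part of its base point differs from that of $\tau_J^\circ$ by an element of $\xi_-\kk_0$, so it can be exponentiated.

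Let $u(t)$ be the scalar part of this base point modulo $\mathfrak m$. Let $\varpi=du(0)$, whose entries lie in $\kk_0[y]$. Step 2 will show that the Hessian of $u$ is non-degenerate. Curves of $X_J$ that are contracted in $Y$ have $c_1<0$. So Lemma~\ref{l:saddle} gives a frame over $\kk$,
\[
I^\vee=\int e^{-t\cdot\varpi/z}I(t)\,dt/z^{r/2}=M_{X_J}(\tau^\vee)\Theta^\vee .
\]
For dimension reasons, each coefficient of $\Omega^{[\Theta^\vee1]}_{X_J,\tau^\vee}$ is a finite sum, so this theory is defined over $\kk$.

The $G$-equivariant theory $\Omega_{\Wb,\theta}$ at $p=\varpi$ is also defined over $\kk$. Indeed, by homogeneity the coefficient of a monomial in $Q,x_-,\theta$ is a polynomial in $p$ and $x_+^{\pm1}$, and the exponents of $x_\pm$ are at least $-\omega\cdot\beta$. By (S1), we may test whether $I^\vee$ splits in either $\kk_-$ or $\kk_+$.

\emph{Step 2: the frame over $\kk_-$.}
Insert \eqref{e:corner} for $W_s$ into \eqref{e:IJ}; if $s=0$ there is nothing to insert. Adding $t\cdot p$ to $\theta$ multiplies $M_{\Wb}(\theta)$ by $e^{t\cdot p/z}$. So
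\begin{equation}\label{e:inv}
I(t)=c\int e^{t\cdot p(\lambda)/z}\,\mathbb M(\lambda)\,\Delta(\lambda)\,d\lambda/z^{r/2},
\end{equation}
where $\mathbb M$ is the composite of the frames of Proposition~\ref{p:loc} for $\Wb_s\subset\Wb$ and $X_J\subset\Wb_s$.

We check that this makes sense over $\kk_-$. At the saddle point, $\lambda_l$ is of order $y$ for $l>s$ and of order $y\xi_-^{1/s}$ for $l\le s$. By homogeneity, for each monomial in $Q$ and $\theta$, the first frame is a series in
\[
x_\pm/y^{r\pm\delta}=\xi_\pm\qquad\text{and}\qquad\lambda_l/y\quad(l\le s).
\]
The second is a series in these and in the Novikov variables $x_\pm y^{s-r}/\lambda_1^{s\pm\delta}$ of $\Wb_s$. The latter are of order $\xi_+\xi_-^{-1-\delta/s}$ and $\xi_-^{\delta/s}$. Power series in all these quantities converge in $\kk_-$.

The critical point in \eqref{e:inv} is non-degenerate, because it is so in each of the two integrations. At this point $\Delta\ne0$, and $\Delta\,d\lambda$ is a constant times $dp$. So \eqref{e:inv} is a Fourier transform in the coordinates $p$. In particular $u$ is a Legendre transform, and its Hessian is non-degenerate.

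By Fourier inversion, $I^\vee$ is a constant times $\mathbb M(\lambda)$ at the critical point, where $p(\lambda)=\varpi$. Thus $\Theta^\vee$ factors through the specialization $p=\varpi$. By Proposition~\ref{p:loc} and (S2), $I^\vee$ splits.

\emph{Step 3: the frame over $\kk_+$.}
Write $\mathbb M_+=M_{X_+}(\tau(\lambda))\Theta(\lambda)$ in \eqref{e:corner}. Now all $\lambda_l$ are of order $y\xi_+^{1/r}$. So $\mathbb M_+$ is a series in $\xi_+^{-\delta/r}$ and $\xi_-\xi_+^{\delta/r-1}$, which converges in $\kk_+$.

Measure all degrees in units of $y$ and work modulo $\mathfrak m$. The scalar part of $\tau(\lambda)$ is of order $\xi_+^{1/r}$. The rest of $\tau(\lambda)$ is bounded, and it is topologically nilpotent at the saddle point. So is the difference between $1$ and $\Theta(\lambda)1$ divided by its leading scalar. We may therefore compose $\mathbb M_+$ with $M_{X_J}(\tau_J)\Theta_J$. The flow \eqref{e:HJ} converges before and after composition, since each step gains a factor $\xi_+^{-1/r}$.

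By Theorem~\ref{t:flip} and Lemma~\ref{l:saddle}, formula \eqref{e:inv} holds over $\kk_+$ with this composite in place of $\mathbb M$. Fourier inversion gives
\[
I^\vee=c\,M_{X_J}\bigl(\tau_J(\tau(\lambda))\bigr)\,\Theta_J\,\Theta(\lambda)
\]
at the critical point. By Step 2 and (S1), $I^\vee$ splits. By Proposition~\ref{p:loc}, $\Theta(\lambda)$ splits. So by (S2), $\Theta_J$ splits at $\tau=\tau(\lambda)$.

Finally, $\theta\mapsto\tau(\lambda)$ is a submersion. Indeed, its leading term is restriction to the fixed component $X_+$, which takes the pushforward of a class $\alpha$ to $e(N)\alpha$. Apart from a scalar, its center is topologically nilpotent. So the substitution $\tau=\tau(\lambda)$ is injective on power series that do not involve the unit coordinate. By (S1), $\Theta_J$ splits at the general point $\tau$.
\end{proof}

\subsection{Main theorem}
\begin{proof}[Proof of Theorem~\ref{main}]
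Let $\delta>0$. Part (a) is Theorem~\ref{t:flip}. Proposition~\ref{p:split} gives constants with $c_J^2\Theta_J(z)\Theta_J(-z)^*=1$.

For $J\ne J'$, the map $\Theta_J(z)\Theta_{J'}(-z)^*$ is flat. So its lowest coefficient in $z$ intertwines $d\tau_{J'}(\alpha)\star$ with $d\tau_J(\alpha)\star$. Take $\alpha=d\tau_+(p_k)$. By \eqref{e:IJ}, modulo $\mathfrak n$ the class $d\tau_J(\alpha)$ is $\sum_{j\in J}(-y_j)^k$ plus a nilpotent. These eigenvalues differ for $J$ and $J'$ for some $k\le r$. Hence the map vanishes.

It follows that $\Theta(z)\Theta(-z)^*=1$, and $\Theta$ is an isomorphism by Lemma~\ref{l:betti}. At $z=0$ we have $\Theta_J\alpha=d\tau_J(\alpha)\star\Theta_J1$, so $(d\tau_J)_J$ is invertible. Flatness in $q$ and $Q$ follows by differentiating \eqref{e:flip}, because $\UU_J$ commutes with classes from $Y$. Flatness in $z$ then follows from homogeneity. This proves (b). Since $\Theta$ is a unitary extension of each $c_J\Theta_J$, Proposition~\ref{p:split} gives (c).

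Now let $\delta=0$. After Theorem~\ref{t:flop}, only the ancestor invariants remain. Let $\cc O$ be the field of meromorphic functions on the strip that are Laurent series in $q$ and in $q^{-1}$ near its two ends. Put
\[
\xi=x_-/x_+,\qquad y=x_+^{1/r},\qquad\kk=\cc O(\xi),\qquad\kk_\pm=\CC(\xi)(\!(q^{\pm1})\!),
\]
and identify the two cohomology groups by $\cc G$.

Both $x_+$ and $x_-$ have positive degree. So by Theorem~\ref{t:flop}, the quantum products and the factors of $I_\pm(\theta+t\cdot p)$ are the two expansions of a single set of data over $\kk$. Equations \eqref{e:HJ} then define $(\tau^\vee,\Theta^\vee)$ over $\kk$, as in Step 1. This requires a square root of the Hessian determinant, whose sign does not affect the conclusion.

The frames $\mathbb M_\pm$ are series in $x_+/w_\pm$ and $x_-/w_\pm$, which converge in $\kk_\pm$. By \eqref{e:corner} and Fourier inversion, $(\tau^\vee,\Theta^\vee)$ becomes a constant multiple of $\mathbb M_\pm$ there. Normalize $\Theta^\vee$, extend it to a unitary map over $\kk$, and apply it to $\Omega_{\Wb,\theta}$. By Proposition~\ref{p:loc}, the result has a summand over $\kk$ whose two expansions are $\Omega^{[v]}_{X_\pm,\tau^\vee}$, where $v=\Theta^\vee1$.

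Undoing the translation is a finite sum in each coefficient, for dimension reasons. As in Step 3, $\theta\mapsto\tau^\vee$ is a submersion. Its center lies in $H^0\oplus H^{\ge4}$. For each $Q^\beta$ the ancestor invariants are polynomial in these directions, so we can re-expand at $\tau=0$. Hence corresponding coefficients of $\Omega_{X_+,\tau}$ and $\Omega_{X_-,\tau}$ are the two expansions of one element of $\kk$. This element does not depend on $\xi$, so it lies in $\cc O$.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{l:one}}\label{app}

For (1), consider a line $\Ree u\in\frac12+\ZZ$. On it, Stirling's formula bounds the integrand by a power of $|u|$ times
\[
|q|^{\Ree u}\exp\bigl((|\Imm\zeta|-\pi-\pi\delta/2)\,|\Imm u|\bigr).
\]
So the integral over $\Ree u=-\frac12$ is holomorphic in the strip. Moving the line to the right produces $\sum_{d\ge0}c_d$. The remainder decays factorially if $\delta>0$, and geometrically if $\delta=0$ and $|q|<1$. Moving the line $k$ steps to the left produces $k$ terms of $-\sum_{d<0}c_d$, with remainder $O(|q|^{-k-1/2})$. If $\delta=0$ and $|q|>1$, this remainder tends to zero as $k\to\infty$.

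Part (2) is Barnes' expansion of the Meijer function $G^{n,0}_{m,n}$ \cite[Section 5.7]{Luke}. We check that the saddle-point proof applies in the stated sector. Put $\alpha=\Imm\log y_j$ and $u=-|y_j|v$. The sum is an integral over a Hankel contour around the negative $v$-axis. Its phase is $\delta|y_j|\varphi$, where $\varphi=v(\log v-\ii\alpha-1)$.

By symmetry, assume $0\le\alpha<\pi$. The path of steepest descent through $e^{\ii\alpha}$ has $\Imm\varphi=-\sin\alpha$ and $\Ree\varphi\le-\cos\alpha$. On the closed negative axis, the first condition holds only at $|v|=\sin\alpha/(\pi-\alpha)$. There $\Ree\varphi\ge|v|>-\cos\alpha$, so the path avoids the cut. By continuity from $\alpha=0$, its two ends lie on opposite sides of the cut.

After bending the far ends to rays, we obtain a Hankel contour on which Stirling's expansion is uniform. The saddle-point method now applies, locally uniformly in the parameters. By Cauchy's formula it also applies to nilpotent parameters. \qed

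\end{document}
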